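\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\Gin}{\Gamma_{\rm in}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\dd}{\,\mathrm d}

\title{Quasistatic crack growth in linearized elasticity\\ in arbitrary dimension}
\author{Claude}
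\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the existence of quasistatic evolutions for the Francfort--Marigo model of brittle fracture in linearized elasticity in every dimension $N\ge2$. No assumption is made on the geometry of the cracks or on the size of the displacements. This removes the restriction to the plane in the theorem of Friedrich and Solombrino. The result covers convex heterogeneous elastic energies with $p$-growth and anisotropic toughness. The main new tool is a logarithmic Korn inequality in $GSBD^p$, valid for jump sets of any size, from which we derive a jump transfer lemma. For a homogeneous linearly elastic body in the plane we also show that the evolving crack is closed in the interior of the body.
\end{abstract}

\tableofcontents

\section{Introduction}

In Griffith's theory \cite{Gr}, a crack advances when the elastic energy it releases pays for the new surface. Francfort and Marigo \cite{FM} turned this principle into an evolution problem for a displacement $u(t)$ and a crack $\Gamma(t)$ whose path is unknown. For a linearly elastic body $\Omega\subset\R^N$ the energy is
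\begin{equation}\label{eq:model}
\int_\Omega \tfrac12\,\C e(u):e(u)\dd x+\hn(\Gamma),
\end{equation}
where $e(u)$ is the symmetric part of the gradient. A \emph{quasistatic evolution} driven by a boundary displacement has three properties:
\begin{itemize}
\item[(a)] no competitor with a larger crack and the same boundary values has less energy;
\item[(b)] the crack never heals;
\item[(c)] the change of the energy is the work done by the boundary displacement.
\end{itemize}

\subsection*{Existence results for continuous-time evolution}

Dal Maso and Toader \cite{DT} treated antiplane shear, and Chambolle \cite{Ch} planar elasticity, for cracks with a bounded number of connected components. Francfort and Larsen \cite{FL} dispensed with this bound in the scalar case, in any dimension, by means of their jump transfer lemma in $SBV$. Dal Maso, Francfort and Toader \cite{DFT} extended that approach to finite elasticity. For planar antiplane shear, Babadjian and Giacomini \cite{BG} obtained evolutions with closed cracks.

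The energy \eqref{eq:model} controls only $e(u)$, and its natural domain is Dal Maso's space $GSBD$ \cite{DM}. In this setting Friedrich and Solombrino \cite[Theorem 3.1]{FS} proved existence for $N=2$, with no restriction on the cracks, and stated that they expect the result in all dimensions. See \cite{FSS} for a derivation of this evolution from nonlinear elasticity. The \emph{static} problem is by now understood in every dimension, as regards compactness \cite{CCcomp,CCeq}, density \cite{CCdens}, Korn inequalities for small jump sets \cite{CCF,CCS}, and closedness of minimal cracks \cite{CFI,CCI,FLS}. To our knowledge, the evolution problem has remained open for $N\ge3$.

\subsection*{Challenges in higher dimensions}

The difficulty is to pass to the limit in (a) along a time discretization. Suppose that $u_n\to u$ with bounded energy. A competitor may open the crack $J_u$ at no surface cost, and one has to reproduce this opening on $J_{u_n}$. This is possible if, near almost every point of $J_u$, the set $J_{u_n}$ cuts a small ball in two up to a gap of small area. In $SBV$ the cut is a level set of $u_n$, selected by the coarea formula. This needs a bound on the full gradient.

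Korn inequalities for small jump sets do not provide such a bound, because near $J_u$ the set $J_{u_n}$ is not small. The proof in \cite{FS} relies instead on Friedrich's piecewise Korn inequality \cite{Fr}, which is available in the plane. The same tool is responsible for a restriction to $N=2$ in homogenization \cite{FPS}.

\subsection*{The present paper}

Our main result, Theorem \ref{th:main}, establishes the existence of a quasistatic evolution for all $N\ge2$. The elastic energy may be any differentiable convex density with $p$-growth, $1<p<\infty$. The toughness may depend on position and orientation, and the Dirichlet part of the boundary may be any Borel set. Theorem \ref{th:closed} adds that, for a homogeneous quadratic energy and $N=2$, the crack is closed in $\Omega$ and the displacement is a classical solution outside it. We do not prove closedness for $N\ge3$; as far as we know, this is open even in the scalar case.

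We neither use nor prove a piecewise Korn inequality. It is replaced by the estimate
\begin{equation}\label{eq:intro}
\int_\Omega\frac{|\nabla u|}{|u|+\|e(u)\|_{L^p}}\dd x\le C\big(1+\hn(J_u)\big)
\end{equation}
of Theorem \ref{th:korn}. At a jump point the rescaled strain is much smaller than the jump. Hence $\log|u_n-u^+|$ ranges over a long interval, while \eqref{eq:intro} bounds its gradient in $L^1$. One of its level sets is the required cut. Inequality \eqref{eq:intro} also gives $GSBD^p\cap L^\infty\subset SBV$ in every dimension. This extends a planar result of \cite{Fr}; see \cite{CFIbv} for the question.

To prove \eqref{eq:intro}, we attach rigid motions to the dyadic cubes in which few segments meet $J_u$. Each such cube is linked to one of twice its size, unless many lines meet $J_u$ in two well separated points nearby. A count along lines shows that the cubes where the linking fails have total surface at most $C\hn(J_u)$.

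Several ideas come from earlier work. The use of segments that avoid the jump set is in the spirit of \cite{CCF}, and the count of scales along lines is inspired by the quantitative monotonicity argument of Cheeger, Kleiner and Naor \cite{CKN}. The covering scheme for the jump transfer is that of \cite{FL}. Our notion of limit crack is modelled on the $\sigma^p$- and $\sigma$-convergence of \cite{DFT,GP}, and the passage to continuous time follows \cite{FL,DFT}. The proof of closedness adapts the planar argument of \cite{BG}.

\section{Preliminaries}

\subsection{Basic definitions}

Throughout, $N\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. We write $|E|$ for the Lebesgue measure, $\partial^*E$ for the essential boundary, and $\omega_m$ for the volume of the unit ball of $\R^m$. A \emph{rectifiable} set is a Borel, countably $\hn$-rectifiable set $S$, with normal $\nu_S$. Inclusions between such sets are meant up to $\hn$-null sets. A \emph{rigid motion} is an affine map $a$ with $\nabla a$ skew-symmetric, so that $(a(x)-a(y))\cdot(x-y)=0$. We use \cite{AFP} for standard facts on $BV$ functions and sets of finite perimeter.

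Oriented lines $L=z+\R\xi$, with $\xi\in S^{N-1}$ and $z\in\xi^\perp$, carry the measure $\mathrm dm=\mathrm d\hn(z)\dd\hn(\xi)$. For $F\ge0$ and $K$ rectifiable, polar coordinates and the area formula give
\begin{align}
\iint F(x,y)\dd x\dd y&=\int\!\int_L\int_0^\infty F(x,x+r\xi)\,r^{N-1}\dd r\dd\mathcal H^1(x)\dd m(L),\label{eq:polar}\\
\int\#(K\cap L)\dd m(L)&\le C\hn(K).\label{eq:crofton}
\end{align}
If $P$ is a polynomial of degree at most two, $Q$ is a rectangular box in $\R^d$, and $F\subset Q$ has $|F|\ge|Q|/8$, then
\begin{equation}\label{eq:poly}
\sup_Q|P|\le C_d\fint_F|P|.
\end{equation}
Indeed, by affine invariance and compactness there is $c_d>0$ with $|Q\cap\{|P|<c_d\sup_Q|P|\}|\le|Q|/16$.

\subsection{Function spaces}

We refer to \cite{DM} for $GSBD(U)$. The space $GSBD^p(U)$ consists of those $u\in GSBD(U)$ with $e(u)\in L^p$ and $\hn(J_u)<\infty$. It is a vector space, $J_u$ is rectifiable, and $J_{u+v}\subset J_u\cup J_v$. If $E$ has finite perimeter, then $u\chi_E\in GSBD^p(U)$ and $J_{u\chi_E}\subset J_u\cup\partial^*E$. If $U$ is a bounded Lipschitz set, extension by zero preserves $GSBD^p$ and adds jumps only on $\partial U$.

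For every $\xi\in S^{N-1}$ and a.e.\ line $L$ parallel to $\xi$, the restriction of $u\cdot\xi$ to $L$ is in $SBV_{\rm loc}$, has derivative $e(u)\xi\cdot\xi$, and jumps only on $J_u\cap L$ \cite[Theorems 8.1 and 9.1]{DM}. Hence, for a.e.\ pair $(x,y)$ with $[x,y]\subset U\setminus J_u$,
\begin{equation}\label{eq:segment}
|(u(x)-u(y))\cdot(x-y)|\le|x-y|^2h(x,y),\qquad h(x,y):=\int_0^1|e(u)|(x+s(y-x))\dd s.
\end{equation}
Changing variables in $x$ for $s\le\frac12$ and in $y$ for $s\ge\frac12$, we get for convex $B\subset U$
\begin{equation}\label{eq:h}
\int_B\int_B h\dd x\dd y\le2^N|B|\int_B|e(u)|\dd x.
\end{equation}

We use four known theorems. In each of them $U$ is a bounded Lipschitz domain.

\begin{theorem}[{\cite[Theorem 4.1]{CCS}}]\label{th:ccs}
For every $u\in GSBD^p(U)$ there is $v\in W^{1,p}(U;\R^N)$ with
\[
|\{u\ne v\}|\le C\big(\hn(J_u)\big)^{\frac N{N-1}},\qquad \|e(v)\|_{L^p(U)}\le C\|e(u)\|_{L^p(U)}.
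\]
The constant depends on $p$ and $U$, and does not change under similarities of $U$.
\end{theorem}

As a consequence, $u$ has an approximate gradient $\nabla u$ almost everywhere \cite{CCS}, and $\nabla u=\nabla v$ a.e.\ on $\{u=v\}$.

\begin{theorem}[{\cite[Theorem 1.1]{CCdens}}]\label{th:dens}
For every $u\in GSBD^p(U)$ there are $u_k\in SBV^p(U;\R^N)\cap L^\infty$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\hn(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CCeq}}]\label{th:cc}
Let $\sup_n(\|e(u_n)\|_{L^p(U)}+\hn(J_{u_n}))<\infty$. Along a subsequence there are a Caccioppoli partition $(P_j)_j$ of $U$, rigid motions $a^j_n$, and $u\in GSBD^p(U)$ such that $e(u_n)\wto e(u)$ in $L^p$ and
\[
u_n-a_n^j\to u\ \text{ a.e.\ in }P_j,\qquad |a^i_n-a^j_n|\to\infty\ \text{ a.e.\ in }U\text{ for }i\ne j.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3]{FLS}}]\label{th:dlb}
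Let $\C$ be a constant, symmetric, positive definite tensor on $\R^{N\times N}_{\rm sym}$, and let $M\ge1$. Suppose that $u\in GSBD^2(U)$ satisfies
\[
\int_B\C e(u):e(u)\dd x+M^{-1}\hn(J_u\cap B)\le\int_B\C e(v):e(v)\dd x+M\hn(J_v\cap B)
\]
for all balls $B\Subset U$ and all $v\in GSBD^2(U)$ with $\{v\ne u\}\Subset B$. Then $\hn(J_u\cap B_s(y))\ge\vartheta_0s^{N-1}$ whenever $y\in J_u$ and $B_s(y)\subset U$, where $\vartheta_0=\vartheta_0(N,\C,M)>0$.
\end{theorem}

\section{The model and statement of the main result}

Let $\Omega\subset\R^N$ be a bounded Lipschitz domain and $\Omega'$ an open ball containing $\overline\Omega$. For $w\in W^{1,p}(\Omega';\R^N)$, the admissible displacements are
\[
\cA(w):=\{v\in GSBD^p(\Omega'):\ v=w\text{ a.e.\ in }\Omega'\setminus\overline\Omega\}.
\]
A \emph{crack} is a rectifiable set $\Gamma\subset\overline\Omega$ with $\hn(\Gamma)<\infty$. A displacement may miss its boundary value, but then it jumps on $\partial\Omega$. The elastic and surface energies are
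\[
\cW(v):=\int_\Omega W(x,e(v))\dd x,\qquad \cK(\Gamma):=\int_\Gamma\kappa(x,\nu_\Gamma)\dd\hn .
\]
We assume that $\kappa$ is continuous on $\R^N\times\R^N$ and that $\kappa(x,\cdot)$ is a norm for every $x$. The density $W\ge0$ is measurable in $x$, convex and of class $C^1$ in $\xi\in\R^{N\times N}_{\rm sym}$, and satisfies, for some $c,C>0$,
\[
c|\xi|^p-C\le W(x,\xi)\le C(1+|\xi|^p).
\]
It follows that $|\partial_\xi W|\le C(1+|\xi|^{p-1})$. The \emph{stress} of $v$ is $\partial_\xi W(\cdot,e(v))\in L^{p'}(\Omega)$, and $\langle\cdot,\cdot\rangle$ denotes the pairing of $L^{p'}(\Omega)$ with $L^p(\Omega)$.

A pair $(u,\Gamma)$ is \emph{stable for $w$} if $u\in\cA(w)$, $J_u\subset\Gamma$, and
\begin{equation}\label{eq:stable}
\cW(u)\le\cW(v)+\cK(J_v\setminus\Gamma)\qquad\text{for all }v\in\cA(w).
\end{equation}

\begin{theorem}\label{th:main}
Let $N\ge2$, let $g\in W^{1,1}_{\rm loc}([0,\infty);W^{1,p}(\Omega';\R^N))$, and let $\Gin$ be a crack. The functional $\cW(v)+\cK(J_v\setminus\Gin)$ attains its minimum on $\cA(g(0))$. For every minimizer $u_0$ there is a map $t\mapsto(u(t),\Gamma(t))$ on $[0,\infty)$, with $u(0)=u_0$ and $\Gamma(0)=\Gin\cup J_{u_0}$, such that:
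\begin{itemize}
\item[(a)] $(u(t),\Gamma(t))$ is stable for $g(t)$, for every $t\ge0$;
\item[(b)] $\Gamma(s)\subset\Gamma(t)$ whenever $s\le t$;
\item[(c)] the energy $\cE(t):=\cW(u(t))+\cK(\Gamma(t))$ and the stress $\sigma(t)$ of $u(t)$ satisfy
\[
\cE(t)=\cE(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s\qquad\text{for every }t\ge0.
\]
\end{itemize}
Moreover, for every countable dense set $I\subset[0,\infty)$ with $0\in I$ and every $t\ge0$,
\begin{equation}\label{eq:union}
\Gamma(t)=\Gin\cup\bigcup_{\tau\in I,\ \tau\le t}J_{u(\tau)}.
\end{equation}
\end{theorem}

\begin{remark}
To impose the datum only on a Borel set $\partial_D\Omega\subset\partial\Omega$, include $\partial\Omega\setminus\partial_D\Omega$ in $\Gin$. Jumps there are then free, and the energy changes by a constant. The choice $N=p=2$, $W=\frac12\C\xi:\xi$, $\kappa(x,\nu)=|\nu|$ and $\Gin=\partial\Omega\setminus\partial_D\Omega$ gives \cite[Theorem 3.1]{FS}. Any pair $(u_0,\Gamma_0)$ that is stable for $g(0)$ is an admissible initial state: take $\Gin=\Gamma_0$.
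\end{remark}

\begin{theorem}\label{th:closed}
Let $N=p=2$ and $W=\frac12\C\xi:\xi$, with $\C$ constant, symmetric and positive definite. Assume that $\Gin\cap\Omega$ is relatively closed in $\Omega$. Then the evolution in Theorem \ref{th:main} can be chosen so that, for every $t\ge0$:
\begin{itemize}
\item[(i)] $\Gamma(t)\cap\Omega$ is relatively closed in $\Omega$;
\item[(ii)] $u(t)$ is smooth in $\Omega\setminus\Gamma(t)$ and solves $\operatorname{div}\C e(u(t))=0$ there;
\item[(iii)] $\mathcal H^1(\Gamma(t)\cap B_r(x))\ge\vartheta r$ if $x\in\Gamma(t)$ and $B_r(x)\subset\Omega\setminus\Gin$, where $\vartheta>0$ depends only on $\C$ and $\kappa$.
\end{itemize}
\end{theorem}

\section{A logarithmic Korn inequality in GSBD}

This section is devoted to the following estimate and two of its consequences.

\begin{theorem}\label{th:korn}
Let $U\subset\R^N$ be a bounded Lipschitz domain. There is $C=C(U,p)$ such that, for all $u\in GSBD^p(U)$ and all $\lambda>0$ with $\lambda\ge\|e(u)\|_{L^p(U)}$,
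\begin{equation}\label{eq:korn}
\int_U\frac{|\nabla u|}{|u|+\lambda}\dd x\le C\big(1+\hn(J_u)\big).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:cut}
Let $B$ be a ball of radius $r$ and $u\in GSBD^p(B)$. Let $0<\lambda<s$ with $\lambda\ge r^{1-N/p}\|e(u)\|_{L^p(B)}$. Then there is a set of finite perimeter $E\subset B$ such that $\{|u|<\lambda\}\subset E\subset\{|u|\le s\}$ up to Lebesgue null sets, and
\[
\hn\big((\partial^*E\cap B)\setminus J_u\big)\le C(N,p)\,\frac{r^{N-1}+\hn(J_u)}{\log(s/\lambda)}.
\]
\end{corollary}

\begin{corollary}\label{cor:bv}
If $U$ is a bounded Lipschitz domain and $u\in GSBD^p(U)\cap L^\infty(U;\R^N)$, then $u\in SBV(U;\R^N)$ and
\[
|Du|(U)\le C(U,p)\big(\|u\|_{L^\infty}+\|e(u)\|_{L^p}\big)\big(1+\hn(J_u)\big).
\]
\end{corollary}

\subsection{Chains of cubes}

Extend $u$ by zero to $\R^N$. Let $K$ be the jump set of the extension and $f:=|e(u)|$. A pair $(x,y)$ is \emph{blocked} if $[x,y]\cap K\ne\emptyset$, and \emph{free} otherwise. Let $\cD_k$ be the family of open dyadic cubes of side $2^{-k}$. A cube $Q$ has center $x_Q$ and side $\ell_Q$. In this subsection all constants depend only on $N$.

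We call $Q$ \emph{clean} if the blocked pairs in $Q\times Q$ have measure at most $\delta|Q|^2$, where $\delta$ is fixed by the next lemma.

\begin{lemma}\label{lem:clean}
There is $\delta>0$ such that every clean cube $Q$ admits a rigid motion $a_Q$ with
\begin{equation}\label{eq:aQ}
|u-a_Q|\le C\ell_Q\fint_Qf\qquad\text{on a subset of $Q$ of measure at least }\tfrac{31}{32}|Q|.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, let $\ell_Q=1$, and put $\eps:=\int_Qf$. Call $(x,y)\in Q\times Q$ exceptional if $|(u(x)-u(y))\cdot(x-y)|>N\eps/\delta$. By \eqref{eq:segment}, \eqref{eq:h} and Markov's inequality, exceptional pairs have measure at most $(1+2^N)\delta$.

Fix small balls $B_0,\dots,B_N\subset Q$ such that the simplices with vertices $x_i\in B_i$ are uniformly nondegenerate. Choose $x_i\in B_i$ independently and uniformly. The probability that some pair $(x_i,x_j)$ is exceptional is at most $C\delta$. So is the expected measure of the set $Y$ of those $y\in Q$ for which some pair $(x_i,y)$ is exceptional. For small $\delta$ we can therefore fix the points so that no pair $(x_i,x_j)$ is exceptional and $|Y|\le\frac1{32}$.

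Let $b$ be the affine map with $b(x_i)=u(x_i)$ for all $i$. Then $|e(b)(x_i-x_j)\cdot(x_i-x_j)|\le C\eps$ for all $i,j$, and polarization gives $|e(b)|\le C\eps$. The rigid motion $a_Q(x):=b(x)-e(b)(x-x_0)$ thus satisfies $|u(x_i)-a_Q(x_i)|\le C\eps$. For $y\in Q\setminus Y$ and every $i$ it follows that
\[
|(u(y)-a_Q(y))\cdot(y-x_i)|=\big|(u(y)-u(x_i))\cdot(y-x_i)+(u(x_i)-a_Q(x_i))\cdot(y-x_i)\big|\le C\eps .
\]
Taking differences, $|(u(y)-a_Q(y))\cdot(x_i-x_0)|\le C\eps$ for all $i$. This gives \eqref{eq:aQ}.
\end{proof}

Given $\Lambda\ge2\sqrt N$ and $\eta\in(0,1)$, set $Q^*:=B_{4\Lambda\ell_Q}(x_Q)$. A line $L$ is \emph{split at $Q$} if $K\cap L\cap Q^*$ contains two points at distance at least $\eta\ell_Q$. We call $Q$ \emph{bad} if the lines split at $Q$ have $m$-measure larger than $\eta\ell_Q^{N-1}$.

\begin{lemma}\label{lem:parent}
One can fix $\Lambda$ and $\eta$ so that the following holds. For every clean dyadic cube $Q$ that is not bad there is a clean dyadic cube $Q'\subset B_{3\Lambda\ell_Q}(x_Q)$, with $\ell_{Q'}=2\ell_Q$, such that
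\begin{equation}\label{eq:link}
\ell_Q^{-1}\sup_{Q^*}|a_Q-a_{Q'}|+|\nabla a_Q-\nabla a_{Q'}|\le C\fint_{Q^*}f.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_Q=1$. Let $\mathcal F$ be the family of dyadic cubes of side $2$ that meet $B_{\Lambda+\sqrt N}(x_Q)$. They lie in $B_{\Lambda+3\sqrt N}(x_Q)\subset B_{3\Lambda}(x_Q)$. In Steps 1 and 2, $C$ does not depend on $\Lambda$ or $\eta$.

\emph{Step 1 (Most cubes of $\mathcal F$ are clean).} We use \eqref{eq:polar} to measure the blocked pairs in $Q^*\times Q^*$ with $|x-y|\le2\sqrt N$. On a line that is not split, the point $x$ is confined to an interval of length $1+2\sqrt N$. On a split line it is confined to an interval of length $8\Lambda$. The lines meeting $Q^*$ have measure $C\Lambda^{N-1}$, and the split ones have measure at most $1$. Hence these pairs have measure at most $C\Lambda^{N-1}$. Each cube of $\mathcal F$ that is not clean contributes at least $\delta|Q'|^2$. The total volume of such cubes is therefore at most $C\Lambda^{N-1}/\delta$.

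\emph{Step 2 (Almost half of the rays from $Q$ are free).} Consider the pairs $(x,\xi)\in Q\times S^{N-1}$ for which both segments $[x,x\pm\Lambda\xi]$ meet $K$. On a line that is not split, such points $x$ occupy length at most $\eta$. On a split line they occupy length at most $\sqrt N$. So these pairs have measure at most $C\eta$. Fix $\eta$ so small that they form at most a quarter of $Q\times S^{N-1}$. By the symmetry $\xi\mapsto-\xi$, the segment $[x,x+\Lambda\xi]$ avoids $K$ for at least $\frac38$ of all $(x,\xi)$. Thus the free pairs in $Q\times B_{\Lambda+\sqrt N}(x_Q)$ have measure at least $\frac38\omega_N\Lambda^N$.

Suppose that for each clean $Q'\in\mathcal F$ less than a quarter of $Q\times Q'$ is free. Then Step 1 gives
\[
\tfrac38\omega_N\Lambda^N\le\tfrac14\omega_N(\Lambda+3\sqrt N)^N+C\Lambda^{N-1}/\delta .
\]
We fix $\Lambda$ so large that this is false. There is then a clean $Q'\in\mathcal F$ such that at least a quarter of $Q\times Q'$ is free.

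\emph{Step 3 (Comparison of the rigid motions).} Put $\eps:=\fint_{Q^*}f$ and $b:=a_Q-a_{Q'}$. From the free pairs $(x,y)\in Q\times Q'$, discard those for which \eqref{eq:aQ} fails at $x$ for $Q$ or at $y$ for $Q'$. They form at most $\frac1{16}$ of $Q\times Q'$. Discard also those with $h(x,y)>C\eps$. For large $C$ they form at most another $\frac1{16}$, by \eqref{eq:h}. On the remaining pairs, \eqref{eq:segment} gives
\[
|b(x)\cdot(x-y)|=|(a_Q(x)-a_{Q'}(y))\cdot(x-y)|\le C\eps .
\]
By \eqref{eq:poly} this holds on all of $Q\times Q'$, with a larger constant. Varying $y$ gives $\sup_Q|b|\le C\eps$. Since $b$ is affine, \eqref{eq:link} follows.
\end{proof}

We fix one such cube $Q'$ for each $Q$ and call it the \emph{parent} of $Q$. The next lemma controls the cubes that have no parent.

\begin{lemma}\label{lem:pack}
We have $\sum_{Q\ \rm bad}\ell_Q^{N-1}\le C\hn(K)$, where the sum runs over dyadic cubes of all sizes.
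\end{lemma}

\begin{proof}
Let $L$ be a line for which $S:=K\cap L$ is finite and nonempty. We claim that $L$ is split at no more than $C\#S$ cubes.

Enumerate $S$ as $s_1,s_2,\dots$, choosing each $s_j$ with $j\ge2$ to maximize its distance $d_j$ from $\{s_1,\dots,s_{j-1}\}$. Put $d_1:=\infty$. The sequence $d_j$ is nonincreasing. For every $\tau>0$, each point of $S$ is at distance less than $\tau$ from some $s_j$ with $d_j\ge\tau$.

Suppose that $L$ is split at $Q$, and take $\tau=\eta\ell_Q/2$. The two points in the definition of a split line are then at distance less than $\tau$ from two distinct points $s_i$, $s_j$ with $i<j$ and $d_j\ge\tau$. Therefore
\[
\tfrac\eta2\ell_Q\le d_j\le|s_i-s_j|\le(8\Lambda+1)\ell_Q,\qquad|s_j-x_Q|\le(4\Lambda+1)\ell_Q.
\]
For a given $j$, only boundedly many dyadic cubes satisfy these conditions. This proves the claim. Integrating over $L$ and using \eqref{eq:crofton}, we obtain
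\[
\eta\sum_{Q\ \rm bad}\ell_Q^{N-1}\le\sum_Qm(\{L\text{ split at }Q\})\le C\int\#(K\cap L)\dd m\le C\hn(K).\qedhere
\]
\end{proof}

\subsection{Proof of the inequality}

For a rigid motion $a$, set $\rho_a:=|\nabla a|/|a|$, with $\rho_a:=0$ if $\nabla a=0$. The next lemma uses that a nonzero skew-symmetric matrix has rank at least two.

\begin{lemma}\label{lem:hardy}
Let $1<p<2$, and let $B$ be a ball or a cube of diameter $\ell$. For every rigid motion $a$ and every $w\in W^{1,p}(B;\R^N)$,
\[
\|\rho_aw\|_{L^p(B)}\le C\big(\|\nabla w\|_{L^p(B)}+\ell^{-1}\|w\|_{L^p(B)}\big),\qquad\int_B\rho_a\dd x\le C\ell^{N-1},
\]
where $C=C(N,p)$.
\end{lemma}

\begin{proof}
Let $A:=\nabla a\ne0$. There is an invariant two-dimensional plane on which $A$ is a rotation multiplied by the operator norm of $A$. Let $\pi$ be the orthogonal projection onto this plane. Then $\pi a(x)=A\pi(x-z)$ for some $z$, and hence $\rho_a(x)\le C/|\pi(x-z)|$.

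Extend $w$ to a compactly supported function with $\|\nabla w\|_{L^p(\R^N)}$ bounded by the right-hand side of the first estimate. On each parallel plane apply Hardy's inequality $\int_{\R^2}|y|^{-p}|w|^p\le C\int_{\R^2}|\nabla w|^p$, which holds for $p<2$. This proves the first estimate. The second follows by taking $w$ constant and using H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:korn}]
Since $U$ is bounded, the statement for one exponent implies it for all larger ones. So we assume $p<2$. Dividing $u$ by $\lambda$, we also assume $\lambda=1$ and $\|f\|_{L^p}\le1$. Put $M:=1+\hn(K)$, so that $M\le C(1+\hn(J_u))$.

\emph{Step 1 (Roots).} A clean cube in $\bigcup_{k\ge0}\cD_k$ is a \emph{root} if it is bad or has side $1$. Starting from any clean $Q\in\cD_k$ with $k\ge0$ and passing repeatedly to the parent, we reach a first root $R(Q)$. Write $\rho_Q:=\rho_{a_{R(Q)}}$. If $Q=Q_0,Q_1,\dots,Q_n=R(Q)$ is this chain and $x\in Q$, then
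\[
|x-x_{Q_i}|\le\tfrac{\sqrt N}2\ell_{Q_0}+3\Lambda\sum_{l<i}\ell_{Q_l}<4\Lambda\ell_{Q_i}.
\]
Thus $x\in Q_i^*$ for all $i$. Let $\mathcal R$ be the family of roots $R$ with $R^*\cap U\ne\emptyset$. By Lemmas \ref{lem:pack} and \ref{lem:hardy},
\begin{equation}\label{eq:roots}
\sum_{R\in\mathcal R}\int_{R^*}\rho_R\dd x\le C\sum_{R\in\mathcal R}\ell_R^{N-1}\le CM.
\end{equation}

\emph{Step 2 (Starting cubes).} Call $Q$ \emph{light} if $\hn(K\cap Q)\le\gamma\ell_Q^{N-1}$, where $\gamma=\gamma(N,p)>0$ is small. By \eqref{eq:polar} and \eqref{eq:crofton}, the blocked pairs in $Q\times Q$ have measure at most $C\ell_Q^{N+1}\hn(K\cap Q)$. So light cubes are clean if $\gamma$ is small enough. For a light cube, Theorem \ref{th:ccs} gives $v_Q\in W^{1,p}(Q;\R^N)$ with $\|e(v_Q)\|_{L^p(Q)}\le C\|f\|_{L^p(Q)}$ and, for small $\gamma$,
\[
|Q\cap\{u\ne v_Q\}|\le\min\{\tfrac12|Q|,\ \ell_Q\hn(K\cap Q)\}.
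\]
We claim that $w_Q:=v_Q-a_Q$ satisfies
\begin{equation}\label{eq:wQ}
\|\nabla w_Q\|_{L^p(Q)}+\ell_Q^{-1}\|w_Q\|_{L^p(Q)}\le C\|f\|_{L^p(Q)}.
\end{equation}
The classical Korn inequality gives this with some rigid motion $a$ in place of $a_Q$. On at least a quarter of $Q$ we have both $u=v_Q$ and \eqref{eq:aQ}. Hence \eqref{eq:poly} yields $\sup_Q|a-a_Q|\le C\ell_Q(\fint_Qf^p)^{1/p}$, and \eqref{eq:wQ} follows.

Let $Z_k$ be the union of the cubes of $\cD_k$ that are not light and of the sets $Q\cap\{u\ne v_Q\}$ with $Q\in\cD_k$ light. Then $|Z_k|\le C2^{-k}\hn(K)$. For a.e.\ $x\in U$ there is therefore a smallest $j(x)\ge0$ with $x\notin Z_{j(x)}$, and
\begin{equation}\label{eq:tail}
|\{x\in U:\ j(x)\ge k\}|\le C2^{-k}M\qquad\text{for all }k\ge0.
\end{equation}

\emph{Step 3 (Errors at one scale).} If $Q$ is clean and not a root, put $b_Q:=a_Q-a_{Q'}$. For $k\ge0$ define
\[
G_k:=\sum_{\substack{Q\in\cD_k\\ \text{light}}}\chi_Q\big(|\nabla w_Q|+\rho_Q|w_Q|\big)+\sum_{\substack{Q\in\cD_k\\ \text{clean, not a root}}}\chi_{Q^*}\big(|\nabla b_Q|+\rho_Q|b_Q|\big).
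\]
By Lemma \ref{lem:hardy}, \eqref{eq:wQ} and \eqref{eq:link}, the $L^p$ norm of each summand is at most $C\|f\|_{L^p(Q^*)}$. The balls $Q^*$ with $Q\in\cD_k$ have bounded overlap. Hence
\begin{equation}\label{eq:Gk}
\|G_k\|_{L^p(\R^N)}\le C\qquad\text{for all }k\ge0.
\end{equation}

\emph{Step 4 (Conclusion).} For a.e.\ $x\in U$, let $Q_0\in\cD_{j(x)}$ be the light cube containing $x$, and let $Q_0,\dots,Q_n=R$ be its chain. At the point $x$ we have $u-a_R=w_{Q_0}+\sum_{i<n}b_{Q_i}$, and the same identity holds for the gradients. All cubes of the chain have the root $R$. Therefore, at $x$,
\[
|\nabla u-\nabla a_R|+\rho_R|u-a_R|\le\sum_{k=0}^{j(x)}G_k .
\]
Moreover $|a_R|\le(1+|u|)(1+|u-a_R|)$, which gives $|\nabla a_R|/(1+|u|)\le\rho_R(1+|u-a_R|)$. Combining the two bounds, we find that a.e.\ in $U$
\[
\frac{|\nabla u|}{1+|u|}\le\sum_{k\ge0}G_k\,\chi_{\{j\ge k\}}+\sum_{R\in\mathcal R}\rho_R\,\chi_{R^*}.
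\]
By H\"older's inequality, \eqref{eq:roots}, \eqref{eq:tail} and \eqref{eq:Gk}, the integral of the right-hand side over $U$ is at most $C\sum_{k\ge0}(2^{-k}M)^{1/p'}+CM\le CM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cut}]
By scaling, let $r=1$. Take $u_k$ from Theorem \ref{th:dens}, with $\|e(u_k)\|_{L^p}\le2\lambda$. The function $\psi_k:=\log\min\{\max\{|u_k|,\lambda\},s\}$ belongs to $SBV(B)$ and jumps only on $J_{u_k}$. It satisfies $|\nabla\psi_k|\le3|\nabla u_k|/(|u_k|+2\lambda)$. The coarea formula and Theorem \ref{th:korn} give
\[
\int_{\log\lambda}^{\log s}\hn\big((\partial^*\{\psi_k<\tau\}\cap B)\setminus J_{u_k}\big)\dd\tau=\int_B|\nabla\psi_k|\dd x\le C\big(1+\hn(J_{u_k})\big).
\]
So a suitable sublevel set $E_k$ satisfies the assertion for $u_k$. The perimeters of the $E_k$ are bounded, and a subsequence converges in measure to a set $E$ with the required inclusions.

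If $F\subset J_u$ is compact, lower semicontinuity of the perimeter in the open set $B\setminus F$ gives
\[
\hn((\partial^*E\cap B)\setminus J_u)\le\liminf_k\hn((\partial^*E_k\cap B)\setminus J_{u_k})+\hn(J_u\setminus F).
\]
The last term can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bv}]
Assume $u\ne0$, and let $T$ be the projection onto the closed ball of radius $\|u\|_{L^\infty}$ centered at the origin. Take $u_k$ from Theorem \ref{th:dens}, and put $\lambda_k:=\|u\|_{L^\infty}+\|e(u_k)\|_{L^p}$. Then $|\nabla T(u_k)|\le2\lambda_k|\nabla u_k|/(|u_k|+\lambda_k)$, and the jumps of $T(u_k)$ have size at most $2\lambda_k$. Theorem \ref{th:korn} bounds $|DT(u_k)|(U)$ by $C\lambda_k(1+\hn(J_{u_k}))$. Since $T(u_k)\to u$ in $L^1$, we get $u\in BV$ together with the estimate.

The slices of $u\cdot\xi$ in the direction $\xi$ have no Cantor part, so the symmetric part of $D^cu$ vanishes. The polar of $D^cu$ has rank one by Alberti's theorem \cite{Al}. No matrix of rank one is skew-symmetric, and hence $D^cu=0$.
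\end{proof}

\section{Jump transfer lemma in GSBD}

From now on, every sequence of cracks $(K_n)_n$ is assumed to satisfy $\sup_n\hn(K_n)<\infty$. Given a unit vector $\nu$, we write $B_r^\pm(x):=\{y\in B_r(x):\pm(y-x)\cdot\nu>0\}$.

\begin{definition}\label{def:sep}
For a crack $K$, set
\[
\beta(K;x,r,\nu):=\inf_E\Big\{r^{1-N}\hn\big((\partial^*E\cap B_r(x))\setminus K\big)+r^{-N}|E\triangle B_r^+(x)|\Big\},
\]
where $E$ ranges over the subsets of $B_r(x)$ of finite perimeter. A rectifiable set $S\subset\overline\Omega$ is \emph{separated by} $(K_n)_n$ if
\[
\lim_{r\to0}\ \limsup_{n\to\infty}\ \beta(K_n;x,r,\nu_S(x))=0\qquad\text{for $\hn$-a.e.\ }x\in S.
\]
\end{definition}

Passing to the complement of $E$ shows that the sign of $\nu_S$ is irrelevant. The sets separated by a given sequence are closed under taking Borel subsets and countable unions. They remain separated if we pass to a subsequence, enlarge the $K_n$, or change the $K_n$ by sets whose measure tends to zero.

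Every crack $\Gamma$ is separated by the constant sequence $\Gamma$. Indeed, a.e.\ $x\in\Gamma$ lies on a $C^1$ hypersurface $\Sigma$ with $\hn((\Sigma\setminus\Gamma)\cap B_r(x))=o(r^{N-1})$, and we can take for $E$ one side of $\Sigma$.

\begin{theorem}\label{th:transfer}
Let the crack $S$ be separated by $(K_n)_n$, and let $\phi\in\cA(w)$. Then there are $\phi_n\in\cA(w)$ such that $|\{\phi_n\ne\phi\}|\to0$, $e(\phi_n)\to e(\phi)$ in $L^p$, and
\[
\hn\big((J_{\phi_n}\setminus K_n)\setminus(J_\phi\setminus S)\big)\to0 .
\]
In particular, $\limsup_n\cK(J_{\phi_n}\setminus K_n)\le\cK(J_\phi\setminus S)$.
\end{theorem}

\begin{proof}
Subtracting $w$, we may assume $w=0$. Put $T:=S\cap J_\phi$ and fix $\theta\in(0,\frac14)$. Constants denoted by $C$ do not depend on $\theta$.

\emph{Step 1 (Choice of the balls).} For a.e.\ $x\in T$, both $T$ and $J_\phi$ have the approximate tangent plane $\nu^\perp$ at $x$, where $\nu=\nu_S(x)$. If $x\in\partial\Omega$, we may assume that $\nu$ is the outer normal to $\Omega$. For a.e.\ such $x$ and all small $r<1$, the ball $B_r=B_r(x)$ has the following properties.
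\begin{itemize}
\item[(1)] $\hn(T\cap B_r)\ge\frac12\omega_{N-1}r^{N-1}$ and $\hn(J_\phi\cap\overline{B_r}\setminus B_{(1-\theta)r})\le C\theta r^{N-1}$.
\item[(2)] If $x\in\Omega$, then $\overline{B_r}\subset\Omega$. If $x\in\partial\Omega$, then $\overline{B_r}\subset\Omega'$ and $|B_r^+\triangle(B_r\setminus\Omega)|\le\theta^2r^N$.
\item[(3)] For all large $n$ there is $E_n\subset B_r$ with $\hn((\partial^*E_n\cap B_r)\setminus K_n)\le\theta^2r^{N-1}$ and $|E_n\triangle B_r^+|\le\theta^2r^N$.
\item[(4)] There are $v^\pm\in W^{1,p}(B_r;\R^N)$ with $|B_r^\pm\cap\{v^\pm\ne\phi\}|\le C\theta^2r^N$ and $\|e(v^\pm)\|_{L^p(B_r)}\le C_\theta\|e(\phi)\|_{L^p(B_r)}$. If $x\in\partial\Omega$, then $v^+=0$.
\end{itemize}
Only (4) needs an argument. In the caps $\{y\in B_r:\pm(y-x)\cdot\nu>\theta^2r\}$ the set $J_\phi$ has measure $o(r^{N-1})$. Theorem \ref{th:ccs} gives Sobolev functions on the caps that agree with $\phi$ outside a set of volume $o(r^N)$. We extend them to $B_r$ by subtracting the rigid motion from Korn's inequality, applying a Sobolev extension operator, and adding the rigid motion back. The constants depend only on $\theta$, $N$ and $p$. At boundary points, $v^+=0$ is admissible by (2).

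By the Vitali--Besicovitch theorem, finitely many such balls $B^i$, with radii $r_i$ and disjoint closures, cover $T$ up to a set of measure $\theta$. By (1), $\sum_ir_i^{N-1}\le C\hn(T)$. Taking the radii small enough, we also obtain
\begin{equation}\label{eq:smallballs}
\Big|\bigcup\nolimits_iB^i\Big|\le\theta,\qquad(1+2C_\theta)\|e(\phi)\|_{L^p(\bigcup_iB^i)}\le\theta.
\end{equation}

\emph{Step 2 (Construction in one ball).} Let $B_r$ be one of these balls and let $n$ be large. Set
\[
\psi_n:=v^+\chi_{E_n}+v^-\chi_{B_r\setminus E_n},\qquad F_n:=B_r\setminus(E_n\cup\overline\Omega).
\]
By (2)--(4), the sets $B_r\cap\{\psi_n\ne\phi\}$ and $F_n$ have volume at most $C\theta^2r^N$. By Fubini's theorem we can choose $\varrho\in((1-\theta)r,r)$ such that
\begin{equation}\label{eq:sphere}
\hn\big(\partial B_\varrho\cap(\{\psi_n\ne\phi\}\cup F_n)\big)\le C\theta r^{N-1},
\end{equation}
and such that $\phi$, $\psi_n$ and $\chi_{F_n}$ are approximately continuous at $\hn$-a.e.\ point of $\partial B_\varrho$. Define $\phi_n:=\psi_n$ in $B_\varrho\cap\Omega$ and $\phi_n:=\phi$ in the rest of $B_r$.

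Since $\psi_n=0$ in $B_r\setminus(\overline\Omega\cup F_n)$, the function $\phi_n$ arises from $\psi_n\chi_{B_\varrho}+\phi\chi_{B_r\setminus B_\varrho}$ by setting it to zero on $F_n\cap B_\varrho$. Thus $J_{\phi_n}\cap\overline{B_r}$ is contained in the union of the four sets
\[
\partial^*E_n\cap B_r,\qquad\partial B_\varrho\cap\{\psi_n\ne\phi\},\qquad J_\phi\cap\overline{B_r}\setminus B_{(1-\theta)r},\qquad\partial^*(F_n\cap B_\varrho).
\]
The last one occurs only for balls centered on $\partial\Omega$. Let $V:=\Omega'\setminus\overline\Omega$. Since $K_n\cap V=\emptyset$, property (3) and \eqref{eq:sphere} bound the perimeter of $F_n\cap B_\varrho$ in $V$ by $C\theta r^{N-1}$. The trace inequality in $BV(V)$ then bounds its whole perimeter by $C(\theta r^{N-1}+|F_n|)\le C\theta r^{N-1}$. The other three sets are controlled by (3), \eqref{eq:sphere} and (1). Altogether,
\[
\hn\big((J_{\phi_n}\cap\overline{B_r})\setminus K_n\big)\le C\theta r^{N-1}.
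\]

\emph{Step 3 (Conclusion).} Carry out Step 2 in each ball and put $\phi_n:=\phi$ elsewhere. Then $\phi_n\in\cA(0)$. By (4) and \eqref{eq:smallballs}, $|\{\phi_n\ne\phi\}|\le\theta$ and $\|e(\phi_n)-e(\phi)\|_{L^p}\le\theta$. Outside the closed balls $J_{\phi_n}=J_\phi$. Hence, for large $n$,
\[
\hn\big((J_{\phi_n}\setminus K_n)\setminus(J_\phi\setminus S)\big)\le\theta+C\theta\sum_ir_i^{N-1}\le\theta+C\theta\,\hn(T).
\]
A diagonal argument as $\theta\to0$ gives the required sequence. The last assertion follows because the normals of two rectifiable sets agree a.e.\ on their intersection, up to sign.
\end{proof}

\section{A general compactness and existence result}

The next theorem shows that limit jump sets meet the hypothesis of Theorem \ref{th:transfer}. It is the only step of the existence proof that uses the logarithmic Korn inequality.

\begin{theorem}\label{th:comp}
Let $w_n\to w$ in $W^{1,p}(\Omega';\R^N)$, and let $u_n\in\cA(w_n)$ satisfy $\sup_n(\cW(u_n)+\hn(J_{u_n}))<\infty$. Then there are a subsequence and $u\in\cA(w)$ such that $e(u_n)\wto e(u)$ in $L^p$ and $J_u$ is separated by $(J_{u_n})_n$.
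\end{theorem}

\begin{proof}
Apply Theorem \ref{th:cc} in $\Omega'$. Passing to a further subsequence, we may assume that $w_n\to w$ a.e.\ and that the measures $|e(u_n)|^p\dd x+\hn\res J_{u_n}$ converge weakly* to a finite measure $\mu$.

If $|P_j\setminus\overline\Omega|>0$, then $a^j_n$ converges on a set of positive measure, and hence converges to a rigid motion $a$. This can happen for only one index, say $j=1$. Replacing $a^1_n$ by $0$ and $u$ by $u+a\chi_{P_1}$, we obtain $u\in\cA(w)$, and the conclusions of Theorem \ref{th:cc} still hold.

For $\hn$-a.e.\ $x\in J_u$ there is $C_x<\infty$ with $\mu(\overline{B_r(x)})\le C_xr^{N-1}$ for small $r$ \cite[Theorem 2.56]{AFP}. Let $\nu=\nu_{J_u}(x)$, and let $u^\pm(x)$ be the approximate limits of $u$ in $B_r^\pm(x)$. By the structure of Caccioppoli partitions \cite[Theorem 4.17]{AFP}, for a.e.\ $x\in J_u$ there is also an index $j$ with $|B^+_r(x)\setminus P_j|=o(r^N)$. Fix such a point $x$, and set
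\[
z_n:=u_n-a^j_n-u^+(x),\qquad s:=\tfrac12|u^+(x)-u^-(x)|>0.
\]
Then $|z_n|\to z$ a.e., where $z=|u-u^+(x)|$ on $P_j$ and $z=\infty$ elsewhere. In particular $z\ge|u-u^+(x)|$ everywhere. For every $\lambda\in(0,s)$ it follows that
\begin{equation}\label{eq:sides}
|B_r^+(x)\cap\{z\ge\lambda\}|+|B_r^-(x)\cap\{z\le s\}|=o(r^N).
\end{equation}
Moreover, for small $r$,
\[
\limsup_nr^{1-N/p}\|e(z_n)\|_{L^p(B_r(x))}\le C_x^{1/p}r^{1-1/p}<\lambda.
\]
So Corollary \ref{cor:cut} applies to $z_n$ for large $n$. It gives sets $E_n$ with $\{|z_n|<\lambda\}\subset E_n\subset\{|z_n|\le s\}$ in $B_r(x)$. By Fatou's lemma, $\limsup_n|E_n\triangle B_r^+(x)|$ is bounded by the left-hand side of \eqref{eq:sides}. Since $J_{z_n}=J_{u_n}$, we conclude that
\[
\limsup_{r\to0}\ \limsup_{n\to\infty}\ \beta(J_{u_n};x,r,\nu)\le\frac{C(1+C_x)}{\log(s/\lambda)}.
\]
Letting $\lambda\to0$ completes the proof.
\end{proof}

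For a rectifiable set $S$ we write $\mu_S:=\kappa(\cdot,\nu_S)\,\hn\res S$.

\begin{lemma}\label{lem:lsc}
Let $S$ be separated by $(K_n)_n$. Every weak* limit point $\mu$ of $(\mu_{K_n})_n$ satisfies $\mu\ge\mu_S$. In particular, $\cK(S)\le\liminf_n\cK(K_n)$.
\end{lemma}

\begin{proof}
We may assume that $\mu_{K_n}$ converges to $\mu$ and, by exhaustion, that $\hn(S)<\infty$. Let $x\in S$ satisfy the condition in Definition \ref{def:sep} with $\nu=\nu_S(x)$, and let $r_k\to0$. Choose $n_k$ so large that
\[
\beta(K_{n_k};x,r_k,\nu)\to0,\qquad\mu_{K_{n_k}}(B_{r_k}(x))\le\mu(\overline{B_{r_k}(x)})+r_k^N.
\]
Let $E_k$ be almost optimal sets in the definition of $\beta$. After rescaling they converge in measure to a half ball. The continuity of $\kappa$ and the lower semicontinuity of the anisotropic perimeter with density $\kappa(x,\cdot)$ give
\[
\liminf_k\frac{\mu(\overline{B_{r_k}(x)})}{r_k^{N-1}}\ge\liminf_k\frac{\mu_{\partial^*E_k}(B_{r_k}(x))}{r_k^{N-1}}\ge\omega_{N-1}\,\kappa(x,\nu).
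\]
For a.e.\ $x\in S$, the right-hand side is the limit of $r^{1-N}\mu_S(\overline{B_r(x)})$ as $r\to0$. The Besicovitch differentiation theorem gives $\mu\ge\mu_S$.
\end{proof}

\begin{corollary}\label{cor:min}
For every crack $\Gamma$ and every $w\in W^{1,p}(\Omega';\R^N)$, the functional $\cW(v)+\cK(J_v\setminus\Gamma)$ has a minimizer $u$ in $\cA(w)$. For every minimizer, the pair $(u,\Gamma\cup J_u)$ is stable for $w$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:comp} to a minimizing sequence $(u_n)_n$. The functional $\cW$ is weakly lower semicontinuous in the strain. The set $J_u\cup\Gamma$ is separated by $(J_{u_n}\cup\Gamma)_n$, so Lemma \ref{lem:lsc} gives $\cK(J_u\setminus\Gamma)\le\liminf_n\cK(J_{u_n}\setminus\Gamma)$. Stability follows from the inequality $\cK(J_v\setminus\Gamma)\le\cK(J_v\setminus(\Gamma\cup J_u))+\cK(J_u\setminus\Gamma)$.
\end{proof}

\begin{definition}
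A crack $\Gamma$ is the \emph{limit} of $(K_n)_n$ if it is separated by $(K_n)_n$ and contains every crack that is separated by a subsequence.
\end{definition}

The limit is preserved under passing to subsequences. If $\hn(K_n\triangle\Gamma)\to0$, then $\Gamma$ is the limit of $(K_n)_n$. Indeed, $\Gamma$ is separated by $(K_n)_n$. If $S$ is separated by a subsequence, then Lemma \ref{lem:lsc} gives $\cK(S\cup\Gamma)\le\cK(\Gamma)$, so that $S\subset\Gamma$.

\begin{lemma}\label{lem:limit}
Every sequence of cracks with bounded measure has a subsequence that has a limit.
\end{lemma}

\begin{proof}
For an infinite set $I\subset\mathbb N$, let $\alpha(I)$ be the supremum of $\cK(S)$ over the cracks $S$ separated by a subsequence of $(K_n)_{n\in I}$. It is finite by Lemma \ref{lem:lsc}. Starting from $I_1=\mathbb N$, choose infinite sets $I_{k+1}\subset I_k$ and cracks $S_k$ separated by $(K_n)_{n\in I_{k+1}}$ with $\cK(S_k)\ge\alpha(I_k)-1/k$.

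The set $\Gamma:=\bigcup_kS_k$ is separated by the diagonal subsequence, and it has finite measure by Lemma \ref{lem:lsc}. If $S$ is separated by a further subsequence, then so is $S\cup\Gamma$. Hence $\cK(S\cup\Gamma)\le\alpha(I_k)\le\cK(\Gamma)+1/k$ for all $k$, which means $S\subset\Gamma$.
\end{proof}

We can now pass to the limit in the stability condition. The convergence of the stresses is the convex case of an argument from \cite{DFT}.

\begin{proposition}\label{prop:stab}
Let $w_n\to w$ in $W^{1,p}(\Omega';\R^N)$, let $(u_n,K_n)$ be stable for $w_n$, and let $\Gamma$ be the limit of $(K_n)_n$. Then there is $u$ such that $(u,\Gamma)$ is stable for $w$. For every such $u$ and every sequence $\zeta_n\to0$ in $L^p(\Omega;\R^{N\times N}_{\rm sym})$,
\begin{equation}\label{eq:stress}
\cW(u_n)\to\cW(u),\qquad\partial_\xi W(\cdot,e(u_n)+\zeta_n)\wto\partial_\xi W(\cdot,e(u))\quad\text{in }L^{p'}(\Omega).
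\end{equation}
\end{proposition}

\begin{proof}
Stability gives $\cW(u_n)\le\cW(w_n)$, so Theorem \ref{th:comp} applies. Along a subsequence we get $e(u_n)\wto e(u)$, where $u\in\cA(w)$ and $J_u$ is separated by $(K_n)_n$. Hence $J_u\subset\Gamma$.

Given $v\in\cA(w)$, take $v_n$ from Theorem \ref{th:transfer} with $\phi=v$ and $S=\Gamma$. Testing the stability of $u_n$ with $v_n-w+w_n$, we obtain
\[
\cW(u)\le\liminf_n\cW(u_n)\le\limsup_n\cW(u_n)\le\cW(v)+\cK(J_v\setminus\Gamma).
\]
So $(u,\Gamma)$ is stable, and the choice $v=u$ shows that $\cW(u_n)\to\cW(u)$.

Let $\sigma$ be the stress of $u$, and set
\[
D(x,\xi):=W(x,\xi)-W(x,e(u)(x))-\sigma(x):(\xi-e(u)(x))\ge0.
\]
This function is coercive in $\xi$. Where it vanishes it is minimal, so that $\partial_\xi W(x,\xi)=\sigma(x)$. For $\xi_n:=e(u_n)+\zeta_n$, weak convergence and convergence of the energies give $\int_\Omega D(x,\xi_n)\dd x\to0$. Along a subsequence, $D(x,\xi_n(x))\to0$ for a.e.\ $x$. At such points $\xi_n(x)$ is bounded and its limit points are zeros of $D(x,\cdot)$. Thus $\partial_\xi W(\cdot,\xi_n)\to\sigma$ almost everywhere, and weakly in $L^{p'}$ by the growth bound.

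Finally, suppose that $(u',\Gamma)$ is also stable for $w$. Both $u$ and $u'$ minimize $\cW$ on the affine space $\{v\in\cA(w):J_v\subset\Gamma\}$. Hence $\cW(u')=\cW(u)$ and $\langle\sigma,e(u')-e(u)\rangle=0$. This gives $D(\cdot,e(u'))=0$ a.e., so $u'$ has the stress $\sigma$. The limits in \eqref{eq:stress} therefore depend only on $\Gamma$ and $w$, and the whole sequence converges.
\end{proof}

\section{Proof of the existence result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The minimizer $u_0$ exists by Corollary \ref{cor:min}. We will use that, for $v\in GSBD^p(\Omega')$,
\begin{equation}\label{eq:chain}
\cW(v+g(t))-\cW(v+g(s))=\int_s^t\big\langle\partial_\xi W(\cdot,e(v+g(\tau))),e(\dot g(\tau))\big\rangle\dd\tau .
\end{equation}

\emph{Step 1 (Time discretization).} Let $t^k_n:=k2^{-n}$, $u_n^0:=u_0$ and $\Gamma^0_n:=\Gamma(0):=\Gin\cup J_{u_0}$. For $k\ge1$, let $u^k_n$ minimize $\cW(v)+\cK(J_v\setminus\Gamma_n^{k-1})$ on $\cA(g(t_n^k))$, and set $\Gamma^k_n:=\Gamma_n^{k-1}\cup J_{u^k_n}$. For $t\in[t_n^k,t_n^{k+1})$ put
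\[
\tau_n(t):=t_n^k,\qquad g_n(t):=g(t^k_n),\qquad u_n(t):=u_n^k,\qquad\Gamma_n(t):=\Gamma_n^k.
\]
By Corollary \ref{cor:min}, $(u_n(t),\Gamma_n(t))$ is stable for $g_n(t)$. In particular $\cW(u_n(t))\le\cW(g_n(t))$, so the strains are bounded in $L^p$, uniformly on bounded time intervals.

Test the minimality of $u_n^k$ with $u_n^{k-1}-g(t_n^{k-1})+g(t_n^k)$, use \eqref{eq:chain}, and sum over $k$. This gives
\begin{equation}\label{eq:discrete}
\cW(u_n(t))+\cK(\Gamma_n(t))\le\cE(0)+\int_0^{\tau_n(t)}\langle\sigma_n(s),e(\dot g(s))\rangle\dd s,
\end{equation}
where $\sigma_n(s):=\partial_\xi W(\cdot,e(u_n(s))+e(g(s)-g_n(s)))$. The $\sigma_n(s)$ are bounded in $L^{p'}$ on bounded time intervals. Hence $\hn(\Gamma_n(t))$ is bounded there as well.

\emph{Step 2 (The crack).} By Lemma \ref{lem:limit} and a diagonal argument, we may assume that $(\Gamma_n(s))_n$ has a limit $\Gamma^*(s)$ for every rational $s>0$. By the definition of limit, $\Gamma(0)\subset\Gamma^*(s)\subset\Gamma^*(s')$ for $s<s'$. For $t>0$ define
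\[
\Gamma(t):=\bigcup_{s\in\mathbb Q,\ 0<s<t}\Gamma^*(s).
\]
Then (b) holds, and $\Gamma(t)=\bigcup_{s<t}\Gamma(s)$ for $t>0$. Let $\Theta$ consist of $0$ and of the countably many discontinuity points of $t\mapsto\cK(\Gamma(t))$.

For $t\notin\Theta$, the crack $\Gamma(t)$ is the limit of $(\Gamma_n(t))_n$. Indeed, it is separated by this sequence, because each $\Gamma^*(s)$ with $s<t$ is. A crack separated by a subsequence lies in $\Gamma^*(s)$ for all rational $s>t$. It thus lies in $\Gamma(t')$ for all $t'>t$, and so in $\Gamma(t)$.

\emph{Step 3 (Stability and the upper energy estimate).} For $t\notin\Theta$, Proposition \ref{prop:stab} provides $u(t)$ such that $(u(t),\Gamma(t))$ is stable for $g(t)$. It also gives $\cW(u_n(t))\to\cW(u(t))$ and $\sigma_n(t)\wto\sigma(t)$. In particular $\sigma$ is measurable. By \eqref{eq:discrete}, Lemma \ref{lem:lsc} and dominated convergence, for $t\notin\Theta$ we have
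\begin{equation}\label{eq:upper}
\cE(t)\le\cW(u(t))+\limsup_n\cK(\Gamma_n(t))\le\cE(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s .
\end{equation}
If $0<t\in\Theta$, choose $t_k\uparrow t$ with $t_k\notin\Theta$. Then $\hn(\Gamma(t)\setminus\Gamma(t_k))\to0$. Proposition \ref{prop:stab}, applied to $(u(t_k),\Gamma(t_k))$, provides $u(t)$ with $(u(t),\Gamma(t))$ stable for $g(t)$ and $\cE(t_k)\to\cE(t)$. So (a) holds, and the inequality between the outer terms of \eqref{eq:upper} holds for every $t$.

\emph{Step 4 (The lower energy estimate).} Let $I$ be countable and dense with $0\in I$, and let $\Gamma_I(t)$ denote the right-hand side of \eqref{eq:union}. Clearly $\Gamma_I(t)\subset\Gamma(t)$. Fix $t\in I$ with $t>0$, and take a partition $0=s_0<\dots<s_l=t$ with all $s_i\in I$.

Test the stability at time $s_{i-1}$ with $u(s_i)-g(s_i)+g(s_{i-1})$. The sets $J_{u(s_i)}\setminus\Gamma(s_{i-1})$ are essentially disjoint subsets of $\Gamma_I(t)\setminus\Gamma(0)$. Summing over $i$ and using \eqref{eq:chain}, we find
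\[
\cW(u(t))+\cK(\Gamma_I(t))\ge\cE(0)+\int_0^t\langle\hat\sigma(s),e(\dot g(s))\rangle\dd s,
\]
where $\hat\sigma(s):=\partial_\xi W(\cdot,e(u(s_i))+e(g(s)-g(s_i)))$ for $s\in(s_{i-1},s_i]$.

Let the mesh of the partition tend to zero. For $s\notin\Theta$, the right endpoint $s_i$ of the interval containing $s$ tends to $s$, and $\hn(\Gamma(s_i)\setminus\Gamma(s))\to0$. Proposition \ref{prop:stab} gives $\hat\sigma(s)\wto\sigma(s)$. By dominated convergence and Step 3,
\[
\cW(u(t))+\cK(\Gamma_I(t))\ge\cE(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s\ge\cW(u(t))+\cK(\Gamma(t)).
\]
Hence equality holds throughout, and $\Gamma_I(t)=\Gamma(t)$ for $t\in I$. Since any given time can be added to $I$, property (c) holds for all $t$. Finally, for every $t>0$,
\[
\Gamma(t)=\bigcup_{s\in I,\ s<t}\Gamma(s)\subset\Gamma_I(t),
\]
which proves \eqref{eq:union}.
\end{proof}

\begin{remark}\label{rem:measures}
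Let $t\notin\Theta$. By (c), equality holds in \eqref{eq:upper}. Together with Lemma \ref{lem:lsc}, this gives $\cK(\Gamma_n(t))\to\cK(\Gamma(t))$. Every weak* limit point of $\mu_{\Gamma_n(t)}$ then dominates $\mu_{\Gamma(t)}$ and has the same mass. Therefore $\mu_{\Gamma_n(t)}$ converges weakly* to $\mu_{\Gamma(t)}$.
\end{remark}

\section{Closedness of the crack in the plane}

\begin{proof}[Proof of Theorem \ref{th:closed}]
We use the evolution constructed in Section \ref{sec:proof}. Let $\vartheta_0$ be the constant of Theorem \ref{th:dlb}, with $M$ such that $M^{-1}\le2\kappa\le M$ on $\overline\Omega\times S^1$.

\emph{Step 1 (Discrete cracks).} We claim that there is $\eps>0$, depending only on $\C$ and $\kappa$, such that for all $n$, all $t$ and all balls $B_r(x)\subset\Omega\setminus\Gin$,
\begin{equation}\label{eq:elim}
\mu_{\Gamma_n(t)}(B_r(x))<\eps r\quad\Longrightarrow\quad\mu_{\Gamma_n(t)}(B_{r/2}(x))=0.
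\end{equation}
Let $\lambda$ be the image of $\mathcal H^1\res(\Gamma_n(t)\cap B_r(x))$ under $y\mapsto|y-x|$. It is a measure on $\R$ of mass at most $C\eps r$. If $\eps$ is small, the weak $(1,1)$ estimate for the maximal function provides $\varrho\in(r/2,r)$ such that
\[
\lambda\big([\varrho-2s,\varrho+2s]\big)\le\tfrac12\vartheta_0s\qquad\text{for all }s>0.
\]
Suppose that $\mathcal H^1(\Gamma_n(t)\cap B_\varrho(x))>0$. Let $k\ge0$ be the first index with $\mathcal H^1(\Gamma_n^k\cap B_\varrho(x))>0$. The earlier cracks, including $\Gin$, are negligible in $B_\varrho(x)$. So $u_n^k$ minimizes $\cW(v)+\cK(J_v)$ under compactly supported perturbations in this disc, and Theorem \ref{th:dlb} applies there.

Choose $y\in J_{u_n^k}\cap B_\varrho(x)$ and put $s:=\varrho-|y-x|$. The disc $B_s(y)$ lies in the annulus $\{\varrho-2s<|\cdot-x|<\varrho\}$. Therefore
\[
\vartheta_0s\le\mathcal H^1(J_{u_n^k}\cap B_s(y))\le\tfrac12\vartheta_0s .
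\]
This contradiction proves \eqref{eq:elim}.

\emph{Step 2 (Passage to the limit).} We show that \eqref{eq:elim} holds with $\Gamma(t)$ in place of $\Gamma_n(t)$. For $t=0$ the two cracks coincide. Let $t\notin\Theta$ and $\mu_{\Gamma(t)}(B_r(x))<\eps r$. For $r'<r$ close to $r$, Remark \ref{rem:measures} gives $\mu_{\Gamma_n(t)}(B_{r'}(x))<\eps r'$ for large $n$. By Step 1 and weak* convergence, $\mu_{\Gamma(t)}(B_{r'/2}(x))=0$. Now let $r'\uparrow r$. The remaining times follow from $\Gamma(t)=\bigcup_{s<t}\Gamma(s)$.

Thus every $x\in\operatorname{spt}\mu_{\Gamma(t)}$ satisfies $\mu_{\Gamma(t)}(B_r(x))\ge\eps r$ whenever $B_r(x)\subset\Omega\setminus\Gin$. On the other hand, $\Gamma(t)$ has density zero at $\mathcal H^1$-a.e.\ point outside it. Since $\Omega\setminus\Gin$ is open, $\Gamma(t)\cap\Omega$ differs by a null set from the relatively closed set $(\Gin\cup\operatorname{spt}\mu_{\Gamma(t)})\cap\Omega$. With this representative, (i) and (iii) hold.

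In a disc contained in $\Omega\setminus\Gamma(t)$, the jump set of $u(t)$ is negligible, so $u(t)$ belongs to $H^1$ there by Theorem \ref{th:ccs}. Stability gives $\operatorname{div}\C e(u(t))=0$ in the weak sense, and elliptic regularity yields (ii).
\end{proof}

The dimension enters only at the end of Step 1. For $N\ge3$ the lower bound there is $\vartheta_0s^{N-1}$, which does not contradict an upper bound linear in $s$.

\end{document}
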